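\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{pro}{Proposition}
\newcommand{\s}{\sigma}
\newcommand{\e}{\varepsilon}
\newcommand{\n}{\nabla}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\Ck}{\mathcal C_k}
\newcommand{\Gk}{\Gamma_k^+}
\newcommand{\oGk}{\overline\Gamma{}_k^+}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title[Sobolev type inequalities]{Sobolev type inequalities for the $\s_k$-curvature on general compact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Sobolev type inequality of Guan and Wang between the total $\s_k$- and $\s_l$-curvatures, $0\le l<k<n/2$, without assuming local conformal flatness. The best constant is smaller than that of the sphere unless the manifold is conformal to the sphere, and it is attained by a Lipschitz metric. For every $k\ge3$ there are examples in which no admissible $C^2$ metric attains it.
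\end{abstract}
\maketitle

\section{Introduction}

This paper compares the total $\s_k$-curvatures in a conformal class which need not be locally conformally flat. Let $(M,g_0)$ be a smooth, compact, connected Riemannian manifold without boundary, of dimension $n\ge3$. For $g\in[g_0]$ put
\[
S_g=\frac1{n-2}\Big(Ric_g-\frac{R_g}{2(n-1)}g\Big),\qquad \s_j(g)=\s_j(g^{-1}S_g),
\]
where $\s_j$ is the $j$th elementary symmetric function of the eigenvalues and $\s_0=1$. Following Viaclovsky \cite{V}, consider
\[
E_j(g)=\int_M\s_j(g)\,dg,\qquad \mathcal F_j(g)=\vol(g)^{-\frac{n-2j}n}E_j(g).
\]
Let $\Gk=\{\s_1>0,\dots,\s_k>0\}$. We call $g$ \emph{admissible}, and write $g\in\Gk$, if $g^{-1}S_g\in\Gk$ everywhere. The set of smooth admissible metrics in $[g_0]$ is denoted by $\Ck$. For $0\le l<k<n/2$ set
\[
\theta=\frac{n-2k}{n-2l},\qquad Y_{k,l}(M,[g_0])=\inf_{g\in\Ck}\frac{E_k(g)}{E_l(g)^\theta}.
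\]
Then $C_S=Y_{k,l}(M,[g_0])^{1/(n-2k)}$ is the best constant in
\begin{equation}\label{sob}
\mathcal F_k(g)^{\frac1{n-2k}}\ge C_S\,\mathcal F_l(g)^{\frac1{n-2l}},\qquad g\in\Ck .
\end{equation}
Up to a dimensional factor, $Y_{1,0}$ is the Yamabe constant.

For oriented locally conformally flat manifolds with $g_0\in\Gk$, Guan and Wang \cite[Theorem 1(A)]{GW} proved three things: $C_S>0$; the infimum is attained by an admissible metric with $\s_k/\s_l$ constant; and $Y_{k,l}(M,[g_0])\le Y_{k,l}(\Sp^n)$. They conjectured that the last bound holds on all compact manifolds. They also showed that the round metric is a minimizer on the sphere, that is,
\begin{equation}\label{sphere}
Y_{k,l}(\Sp^n)=c_kc_l^{-\theta}\vol(\Sp^n)^{1-\theta},\qquad c_j=2^{-j}\tbinom nj .
\end{equation}
We shall use (\ref{sphere}).

For $k=2$, conformal flatness was removed in the works of Ge--Wang \cite{GeW1,GeW2}, Sheng--Trudinger--Wang \cite{STW} and Ge--Lin--Wang \cite{GLW}. For $l=0$ and all $k<n/2$, the strict comparison with the sphere is in \cite{STW}. On locally conformally flat manifolds, Ge--Wang--Wei \cite{GWW} have extended (\ref{sob}) to $\mathcal C_{k-1}$, and Peteranderl \cite{P} has proved a stability estimate for $l=0$.

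These proofs of (\ref{sob}) rely on the fact that $\s_k(g)$ is, up to a factor, the gradient of $E_k$. For $k\ge3$ this is true only in the locally conformally flat case, by Branson--Gover \cite{BG}. The equation $\s_k(g)=1$ has recently been solved without variational structure, in a range of dimensions, by Chen--Gao--Wu \cite{CGW}. To our knowledge, however, even the positivity of $C_S$ was not known on general manifolds for $k\ge3$.

To state our result, let $\overline{\mathcal C}_k$ be the set of metrics $e^{-2u}g_0$ such that $u$ is a uniform limit of functions $u_i$ with $e^{-2u_i}g_0\in\Ck$ and $\sup_i\|du_i\|_\infty<\infty$. These metrics are Lipschitz. By Lemma \ref{cont} below, the measures $\s_j(g)\,dg$, $j\le k$, extend by continuity to $\overline{\mathcal C}_k$, and so does (\ref{sob}).

\begin{thm}\label{main}
Let $0\le l<k<n/2$, and let $(M,g_0)$ be any compact connected manifold with $g_0\in\Gk$.
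\begin{itemize}
\item[(a)] {\bf Sobolev type inequality.} Inequality (\ref{sob}) holds with $C_S>0$.
\item[(b)] {\bf The best constant.} We have
\begin{equation}\label{best}
\frac{Y_{k,l}(M,[g_0])}{Y_{k,l}(\Sp^n)}\le\left(\frac{Y_{1,0}(M,[g_0])}{Y_{1,0}(\Sp^n)}\right)^{\frac{n(k-l)}{n-2l}} .
\end{equation}
Hence $Y_{k,l}(M,[g_0])\le Y_{k,l}(\Sp^n)$, with equality if and only if $(M,g_0)$ is conformally equivalent to the round sphere.
\item[(c)] {\bf Extremal metrics.} Some metric in $\overline{\mathcal C}_k$ attains equality in (\ref{sob}).
\item[(d)] {\bf Inequality with the spherical constant.} For every $\e>0$ there is $\Lambda$ such that all $g=e^{-2u}g_0\in\Ck$ satisfy
\[
\big(Y_{k,l}(\Sp^n)-\e\big)E_l(g)^\theta\le E_k(g)+\Lambda\int_Me^{-(n-2k)u}\,dg_0 .
\]
\end{itemize}
\end{thm}

Part (b) proves the conjecture of Guan and Wang, and (d) is the analogue of Aubin's inequality \cite{A}. In view of \cite{GW,GWW}, one might hope to replace $\overline{\mathcal C}_k$ by $\Ck$ in (c), and $\Ck$ by $\mathcal C_{k-1}$ in (a). Neither is possible.

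\begin{thm}\label{ex}
Whenever $3\le k<n/2$, there is a compact, connected, oriented $(M^n,g_0)$ with $g_0\in\Gk$ such that
\begin{itemize}
\item[(a)] for each $0\le l<k$, no admissible $C^2$ metric in $[g_0]$ attains $Y_{k,l}(M,[g_0])$;
\item[(b)] $E_k(g)<0$ for some $g\in\mathcal C_{k-1}$.
\end{itemize}
\end{thm}

In particular, the description of extremal metrics by the quotient equation does not survive on general manifolds. We do not know whether the extremal metric in Theorem \ref{main} is always more regular than Lipschitz. The inequalities of \cite{GW} for $k\ge n/2$ are not treated here.

No flow is used. The obstruction to a variational structure is the divergence of the Newton transformation. For (a) we absorb it with a weight which decays quickly where $u$ is not very negative; the remaining set has small measure. For (c) and (d) we show that a suitable sup-convolution lowers $E_k$. This gives minimizing sequences with a scale invariant gradient bound, to which a blow-up argument applies. Part (b) is a short variant of the argument of \cite{STW}.

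Section 2 collects algebraic and variational formulas. Section 3 contains the integral estimates, and Section 4 the regularization. Theorem \ref{main} is proved in Section 5, except for the independent part (b), which is left to Section 6. Theorem \ref{ex} is proved in Section 7.

\medskip\noindent{\it Notation.} The case $k=1$ is classical, so we assume $2\le k<n/2$. Derivatives, norms and integrals refer to $g_0$ unless otherwise indicated. A smooth function $u$ is admissible if $e^{-2u}g_0$ is, and $E_j(u)=E_j(e^{-2u}g_0)$. Positive constants $c,C$ depend on $n,k,g_0$ and on any parameters indicated. In Sections 2 and 3 they are uniform under small smooth perturbations of $g_0$.

\section{Some basic facts}

For a symmetric matrix $X$, let $T_j(X)=\partial\s_{j+1}/\partial X$ be the Newton transformation. Its trace is $(n-j)\s_j(X)$, and $T_j(X)(e,e)=\s_j(X|_{e^\perp})$ if $|e|=1$. Quantities with a negative index are zero. We write
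\[
X\preceq Y\quad\text{if}\quad Y-X\in\oGk .
\]
The following facts are standard \cite{Ga,CNS}. The cone $\Gk$ is convex, contains the positive definite matrices, and is a component of $\{\s_k>0\}$. The polarization of $\s_j$, $j\le k$, is nonnegative on $\oGk$. Restriction to a hyperplane maps $\oGk$ into $\overline\Gamma{}^+_{k-1}$. Hence, for $1\le j\le k$ and $s\ge0$,
\begin{align}
0\preceq X\preceq Y&\ \Longrightarrow\ 0\le\s_j(X)\le\s_j(Y),\quad 0\le T_{j-1}(X)\le T_{j-1}(Y),\label{mon}\\
X\succeq sI&\ \Longrightarrow\ \s_j(X)\ge cs\,\s_{j-1}(X),\quad T_{j-1}(X)\ge cs\,T_{j-2}(X).\label{gain}
\end{align}
Indeed, (\ref{gain}) is the inequality $\langle T_{j-1}(X),X-sI\rangle\ge0$ together with its analogue on hyperplanes. We use (\ref{mon}) and (\ref{gain}) constantly. The symbol $\lambda|pq$ denotes the vector $\lambda$ with the entries $p,q$ deleted, and similarly for one or three indices.

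\begin{lem}\label{alg}
Let $\lambda\in\oGk$.
\begin{itemize}
\item[(i)] If $2\le j\le k$ and $p\ne q$, then $|\lambda_q\s_{j-2}(\lambda|pq)|\le C\s_{j-1}(\lambda)$.
\item[(ii)] If $\lambda_1\le-\tau<0$, then $\lambda+\tau e_1-\frac\tau n(1,\dots,1)\in\oGk$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Put $\lambda'=\lambda|pq$. Expanding in $\lambda_p,\lambda_q$ and using Newton's inequality,
\begin{multline*}
\s_{j-1}(\lambda|p)\s_{j-1}(\lambda|q)-\s_j(\lambda)\s_{j-2}(\lambda')\\
=\s_{j-1}(\lambda')^2-\s_j(\lambda')\s_{j-2}(\lambda')\ge c\,\s_{j-1}(\lambda')^2 .
\end{multline*}
So $|\s_{j-1}(\lambda')|\le C\s_{j-1}(\lambda)$. Now use $\lambda_q\s_{j-2}(\lambda')=\s_{j-1}(\lambda|p)-\s_{j-1}(\lambda')$.

(ii) By approximation we may take $\lambda\in\Gk$. Move $\lambda$ with velocity $e_1-\frac1n(1,\dots,1)$ for time $\tau$. Its first entry stays negative. As long as $\lambda\in\Gk$, we therefore have $\s_{k-1}(\lambda)\le\s_{k-1}(\lambda|1)$ and
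\[
\tfrac d{dt}\s_k=\s_{k-1}(\lambda|1)-\tfrac{n-k+1}n\s_{k-1}(\lambda)\ge0 .
\]
Thus $\lambda$ cannot leave $\Gk$.
\end{proof}

Fix $b=\frac{n-2k}{4k}$, and put
\[
Q(\xi)=\tfrac12|\xi|^2I-\xi\otimes\xi,\qquad Q_b(\xi)=Q(\xi)-b\,\xi\otimes\xi .
\]
Since $(-a,1,\dots,1)\in\Gk$ for $a<\frac{n-k}k$, we have
\begin{equation}\label{Q}
Q(\xi)\succeq Q_b(\xi)\succeq c|\xi|^2I .
\end{equation}
The Schouten tensor of $e^{-2u}g_0$ is $A_u=\n^2u-Q(du)+S_{g_0}$. For $w=v+\chi(u-v)$ and $\xi=d(u-v)$, a direct computation gives
\begin{equation}\label{mix}
A_w=\chi'A_u+(1-\chi')A_v+\chi'(1-\chi')Q(\xi)+\chi''\,\xi\otimes\xi .
\end{equation}
So $w$ is admissible if $u,v$ are admissible, $\chi$ is convex and $0\le\chi'\le1$. In particular the admissible functions form a convex set. To an admissible $u$ we associate
\[
H=A_{u/2},\qquad \mu=1+|du|^2 .
\]
By (\ref{Q}) and (\ref{mix}),
\begin{equation}\label{H}
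H\succeq c\mu I,\qquad A_{tu}\preceq2H\ \ (0\le t\le1),\qquad A_{tu}\succeq tH\ \ (0\le t\le\tfrac12).
\end{equation}

For $g=e^{-2u}g_0$ define a one-form and a function by
\begin{align*}
D_j(u)&=e^{-2(j-1)u}\dv_gT_{j-1}(g^{-1}S_g),\\
R_j(u)&=e^{-2ju}\dv_g\dv_gT_{j-1}(g^{-1}S_g).
\end{align*}
Both vanish in the locally conformally flat case.

\begin{lem}\label{div}
$R_j(u)$ is a polynomial in $du$ and $\n^2u$, whose coefficients are universal expressions in the curvature of $g_0$ and its derivatives. If $u$ is admissible and $j\le k$, then
\begin{align}
|\langle D_j(u),\xi\rangle|&\le C\big\{\mu\,\s_{j-2}(A_u)\,T_{j-2}(A_u)(\xi,\xi)\big\}^{1/2},\label{D}\\
|R_j(u)|&\le C\big\{\s_{j-1}(A_u)+\mu\s_{j-2}(A_u)+\mu\s_{j-3}(A_u)\big\}.\label{R}
\end{align}
\end{lem}

\begin{proof}
Let $j\ge2$, $S=S_g$, and let $\mathsf C_{pqr}=\n^g_qS_{rp}-\n^g_rS_{qp}$ be the Cotton tensor of $g$. Take one and then two divergences of
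\[
(T_{j-1})^p_q=\tfrac1{(j-1)!}\,\delta^{p\,p_1\dots p_{j-1}}_{q\,q_1\dots q_{j-1}}S^{q_1}_{p_1}\cdots S^{q_{j-1}}_{p_{j-1}} .
\]
By antisymmetry, derivatives of $S$ enter only through $\mathsf C$ and $\n^g\mathsf C$. In a $g_0$-orthonormal frame in which $A_u$ is diagonal with eigenvalues $\lambda$, we get
\begin{align*}
(D_j)_q&=\pm\sum_{p\ne q}\s_{j-2}(\lambda|pq)\,\mathsf C_{ppq},\\
R_j&=\pm\sum_{p\ne q}\s_{j-2}(\lambda|pq)\,\n^g_q\mathsf C_{ppq}+\sum_{p,q,r\ \rm distinct}\s_{j-3}(\lambda|pqr)\,\mathsf C*\mathsf C ,
\end{align*}
where $\mathsf C*\mathsf C$ stands for universal quadratic expressions.

If $W$ is the Weyl tensor of $g_0$, then $\mathsf C_{pqr}=\mathsf C_{pqr}(g_0)\pm\sum_sW_{psqr}u_s$. This proves the first assertion. It also gives
\[
|\mathsf C|\le C\mu^{1/2},\qquad \n^g_q\mathsf C_{ppq}=\pm W_{pqpq}\lambda_q+O(\mu).
\]
The numbers $\s_{j-2}(\lambda|pq)$ and $\s_{j-3}(\lambda|pqr)$ are nonnegative. Hence $|(D_j)_q|\le C\mu^{1/2}\s_{j-2}(\lambda|q)$, and (\ref{D}) follows from the Cauchy--Schwarz inequality. Lemma \ref{alg}(i) gives (\ref{R}).
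\end{proof}

Let $u_t=u+t\phi$ and $g_t=e^{-2u_t}g_0$. Then $\frac d{dt}A_{u_t}=\n^2_{g_t}\phi$. Integrating by parts in the metric $g_t$, we find for every Lipschitz function $h$
\begin{multline}\label{var}
\frac d{dt}\int h\,\s_j(A_{u_t})\\
=-\int\Big\{T_{j-1}(A_{u_t})\big(dh+(n-2j)h\,du_t,\,d\phi\big)+h\langle D_j(u_t),d\phi\rangle\Big\}.
\end{multline}
Integrating by parts twice, we find for smooth $\eta$
\begin{equation}\label{var2}
\frac d{dt}\int\eta\,\s_j(g_t)\,dg_t=\int\phi\big\{\dv_{g_t}\dv_{g_t}(\eta T_{j-1})-(n-2j)\eta\,\s_j(g_t)\big\}dg_t ,
\end{equation}
where $T_{j-1}=T_{j-1}(g_t^{-1}S_{g_t})$. In particular,
\begin{equation}\label{EL}
\frac d{dt}E_j(u_t)=-\int\phi\,P_j(u_t)e^{-(n-2j)u_t},\qquad P_j(u)=(n-2j)\s_j(A_u)-R_j(u).
\end{equation}
Apply (\ref{var}) to the path $tu$, $0\le t\le\frac12$, and use (\ref{H}) and (\ref{D}). For admissible $u$, $h\ge0$ and $1\le j\le k$, this yields
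\begin{equation}\label{down}
\int h\,\s_j(H)\le C\int\big(h\mu+|dh|\mu^{1/2}\big)\s_{j-1}(H).
\end{equation}

The next lemma is an elementary form of the weak continuity of Hessian measures of Trudinger--Wang \cite{TW}. For conformal versions see Li--Nguyen \cite{LN} and Ma--Wu \cite{MW}.

\begin{lem}\label{cont}
Let $u,v$ be admissible with $C^1$ norms at most $K$, and let $g,g'$ be the corresponding metrics. For $j\le k$ we have $\int\s_j(A_u)\le C_K$ and
\[
\Big|\int\eta\,\s_j(g)\,dg-\int\eta\,\s_j(g')\,dg'\Big|\le C_K\|\eta\|_{C^2}\|u-v\|_\infty .
\]
\end{lem}

\begin{proof}
The first bound follows by iterating (\ref{down}) with $h=1$. For the second, integrate (\ref{var2}) along the segment from $u$ to $v$, and use Lemma \ref{div} and the first bound.
\end{proof}

\section{Integral estimates for admissible metrics}

For admissible $u$ put
\[
N_j=\int\s_j(H)e^{-(n-2j)u},\qquad 0\le j\le k .
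\]
Then $N_0$ is the volume, and $E_j(u)\le2^jN_j$ by (\ref{H}).

\begin{pro}\label{coer}
Every admissible $u$ satisfies
\begin{equation}\label{N}
N_j\le CE_k(u)^{\frac{n-2j}{n-2k}},\qquad 0\le j\le k .
\end{equation}
If $w=(r^2+d(x_0,\cdot)^2)^{-1}$ with $x_0\in M$ and $r>0$, then, uniformly in $x_0$ and $r$,
\begin{equation}\label{hardy}
\int\s_k(H+wI)\,e^{-(n-2k)u}\le CE_k(u).
\end{equation}
Finally, if $l<k$, $E_l(u)=1$ and $E_k(u)\le K$, then $N_0\ge c_K$ and $\min u\le C_K$.
\end{pro}

\begin{proof}
{\it Step 1.} Let $f$ be a positive, continuous, piecewise smooth function on $\R$ with $-f'\ge(n-2k)f$. We write $f,f'$ for $f(u),f'(u)$, and set
\begin{gather*}
X=\int f\s_k(H),\qquad Z=\int|f'|\,T_{k-1}(H)(du,du),\\
\mathcal R=f\big\{\mu\,\s_{k-2}(H)\,T_{k-2}(H)(du,du)\big\}^{1/2}.
\end{gather*}
Let $G(t)=\int f\s_k(A_{tu})$. By (\ref{var}),
\[
G'(t)=\int\big(|f'|-(n-2k)tf\big)T_{k-1}(A_{tu})(du,du)-\int f\langle D_k(tu),du\rangle .
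\]
The factor in parentheses lies between $(1-t)|f'|$ and $|f'|$. Hence (\ref{H}) and (\ref{D}) give
\[
G(1)\ge G(0)+cZ-C\int\mathcal R,\qquad X=G(\tfrac12)\le G(0)+CZ+C\int\mathcal R .
\]
Since $G(0)>0$, there is $C_1$ independent of $f$ such that
\begin{equation}\label{XZ}
X+Z\le C_1\int f\s_k(A_u)+C_1\int\mathcal R .
\end{equation}
We have two bounds for the error, the first by (\ref{gain}):
\begin{equation}\label{err}
\mathcal R\le Cf\big\{\s_k(H)\,T_{k-1}(H)(du,du)\big\}^{1/2},\qquad \mathcal R\le Cf\mu\,\s_{k-2}(H).
\end{equation}

{\it Step 2.} If $h\ge0$ and $|dh|\le Kh\mu^{1/2}$, then for every $\e>0$
\begin{equation}\label{interp}
\int h\mu\,\s_{k-2}(H)\le\e\int h\,\s_k(H)+C_{\e,K}\int h .
\end{equation}
To see this, let $I_j=\int h\mu\s_j(H)$ for $0\le j\le k-2$, and $I_{-1}=\int h$. Let $a\ge1$. Where $\mu>a$ we have $\mu\s_j(H)\le Ca^{-1}\s_k(H)$. The rest of $I_j$ is at most $a\int h\s_j(H)$. So (\ref{down}) gives
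\[
I_j\le Ca^{-1}\int h\,\s_k(H)+C_Ka\,I_{j-1},
\]
and (\ref{interp}) follows by induction on $j$.

{\it Step 3.} We prove (\ref{N}) for $j=0$. By scaling, assume $\int e^{-nu}=1$. For $\beta>n-2k$ and $L>0$ take
\[
f=\min\{e^{-\beta(u+L)},\,e^{-(n-2k)(u+L)}\}.
\]
On $\{u>-L\}$ we have $|f'|=\beta f$. By the first bound in (\ref{err}), we can fix $\beta$, independently of $L$, so that
\[
C_1\int_{\{u>-L\}}\mathcal R\le C\beta^{-1/2}(X+Z)\le\tfrac12(X+Z).
\]
Since $\s_k(H)\ge c\mu^k$, the Sobolev inequality in $W^{1,2k}$, applied to $f^{1/(2k)}$, gives
\begin{equation}\label{fsob}
\|f\|_{n/(n-2k)}\le C_\beta X .
\end{equation}
Let $h=f\min\{1,e^{-u-L}\}$. Then $h\le f$, with equality on $\{u\le-L\}$, and $|dh|\le(\beta+1)h\mu^{1/2}$. By H\"older's inequality and the normalization,
\[
\int h\le e^{-L}\|f\|_{n/(n-2k)}\|e^{-u}\|_{n/(2k)}\le C_\beta e^{-L}X .
\]
The second bound in (\ref{err}) and (\ref{interp}) now give
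\[
C_1\int_{\{u\le-L\}}\mathcal R\le\big(\tfrac18+C_\beta e^{-L}\big)X\le\tfrac14X,
\]
once $L$ is fixed large enough. As $f\le e^{-(n-2k)u}$, (\ref{XZ}) yields $X\le4C_1E_k(u)$.

Choose $L'$ with $e^{-nL'}\vol(g_0)\le\frac12$. The set $\{u\le L'\}$ carries at least half of $\int e^{-nu}$, and $f\ge ce^{-(n-2k)u}$ there. So $X\ge c$ by (\ref{fsob}), and $E_k(u)\ge c$.

{\it Step 4.} Now take $f=e^{-(n-2k)u}$. From (\ref{XZ})--(\ref{interp}), H\"older's inequality and Step 3,
\[
N_k\le CE_k(u)+C\int f\le CE_k(u).
\]
For $1\le j<k$ put $a=k-j+1\ge2$. We have $\mu^a\s_{j-1}(H)\le C\s_k(H)$. So (\ref{down}) and H\"older's inequality give
\begin{equation}\label{holder}
N_j\le C\int\mu\,\s_{j-1}(H)e^{-(n-2j)u}\le CN_k^{1/a}N_{j-1}^{1-1/a}.
\end{equation}
This proves (\ref{N}) by induction. If $E_l(u)=1$ and $E_k(u)\le K$, then (\ref{holder}) for $j=l,\dots,1$ gives $N_0\ge c_K$, and hence $\min u\le C_K$.

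For (\ref{hardy}), let $K_j=\int w^{k-j}\s_j(H)f$. Hardy's inequality in $W^{1,2k}$, valid since $2k<n$, gives $K_0\le CN_k$. As $|dw|\le2w^{3/2}$, (\ref{down}) and Young's inequality give
\[
K_j\le C\int w^{k-j}(\mu+w)\s_{j-1}(H)f\le C(K_{j-1}+N_k).
\]
Thus $K_j\le CE_k(u)$ for all $j\le k$, which implies (\ref{hardy}).
\end{proof}

\section{Regularization of minimizing sequences}

There is no equation from which to derive a gradient estimate. The following deformation takes its place.

\begin{pro}\label{reg}
For every $L>0$ there is $C_L$ with the following property. If $u$ is admissible, $m=\min u$ and $\delta>0$, then there is an admissible $\hat u\ge u$ such that
\begin{gather}
|d\hat u|\le C_L(1+e^{-m})e^{b(\hat u-m)},\label{grad}\\
E_k(\hat u)+L\,|E_l(\hat u)-E_l(u)|\le E_k(u)+\delta .\label{drop}
\end{gather}
\end{pro}

\begin{proof}
Let $K$ be a large constant, to be fixed in terms of $L$ and $g_0$, and let $r_0^{-1}=K(1+e^{-m})$. Define
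\[
\omega(r)=2t-t^{4/3}\quad\text{for } t=r/r_0\in[0,1],\qquad \omega(r)=1\quad\text{for } r\ge r_0 .
\]
For $0<r<r_0$ we have
\begin{equation}\label{om}
\omega\ge t,\qquad 0<\omega'\le2r_0^{-1},\qquad \kappa:=-\omega''=\tfrac49r_0^{-2}t^{-2/3}.
\end{equation}
Put $z=e^{-b(u-m)}\in(0,1]$ and
\[
\tilde z(x)=\min_{y\in M}\{z(y)+\omega(d(x,y))\},\qquad \Theta=1/\tilde z\ge1,\qquad \tilde u=m+b^{-1}\log\Theta .
\]
Then $\tilde u$ is continuous and $\tilde u\ge u$. Where $\tilde u=u$ we have $|dz|\le2/r_0$.

\medskip{\it Step 1. If $\tilde u(x)>u(x)$, there is a smooth function $v\le\tilde u$ near $x$ such that, at $x$,}
\begin{equation}\label{supp}
v=\tilde u,\qquad |dv|\le Cr_0^{-1}\Theta,\qquad A_v\succeq c\,r_0^{-2}\Theta^{4/3}I .
\end{equation}
Here $c,C$ do not depend on $K$. The strict concavity of $\omega$ is exploited as in the method of Ishii--Lions \cite{IL}.

Let $y$ realize the minimum, so that $0<r=d(x,y)<r_0$. Take Fermi coordinates $(s,x')$ along the geodesic from $y=(0,0)$ to $x=(r,0)$, and write $e=ds$. The Christoffel symbols vanish on the geodesic. Let $\ell(s,x')=s(1+O(|x'|^2))$ be the length of the coordinate segment from $(0,x')$ to $(s,x')$. The function
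\[
\psi(s,x')=z(0,x')+\omega(\ell(s,x'))
\]
satisfies $\psi\ge\tilde z$ near $x$, with equality at $x$. We take $v=m-b^{-1}\log\psi$. Below, $z$ is evaluated at $y$, $\psi$ at $x$, and $\omega$ at $r$.

The minimality of $y$ gives $dz=\omega'e$ and $z_{ss}\ge\kappa$. Hence $d\psi=\omega'e$, which proves the gradient bound. Moreover
\[
\psi_{ss}=-\kappa,\qquad \psi_{sx'}=0,\qquad \psi_{x'x'}=z_{x'x'}+O(1),
\]
because $r\omega'\le2$. In terms of $z$, the Schouten tensor is given by
\[
bzA_u=-\n^2z-(bz)^{-1}Q_b(dz)+bzS_{g_0},
\]
and the same formula relates $A_v$ to $\psi$. Choose $C_2$ with $C_2I\ge bzS_{g_0}$ for all $0\le z\le1$. Since $z^{-1}-\psi^{-1}\ge\omega\psi^{-2}$, the admissibility of $u$ and (\ref{Q}) show that
\[
X:=-\n^2z-(b\psi)^{-1}Q_b(\omega'e)+C_2I\succeq c\,\omega\omega'^2\psi^{-2}I .
\]
Replace $X$ by the average of $X$ and its reflection in $e^\perp$. This keeps the last inequality and removes the mixed entries. Then
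\[
b\psi A_v=X+(\kappa+z_{ss})\,e\otimes e+O(1)\succeq X+2\kappa\,e\otimes e-CI .
\]

If $X_{ss}\le-\kappa/2$, Lemma \ref{alg}(ii) gives $X+2\kappa\,e\otimes e\succeq\frac\kappa{2n}I$. Otherwise, since $X_{ss}\le-\kappa+C\omega'^2/\psi+C_2$ and $K$ is large, we have $\omega'^2/\psi\ge c\kappa$. Then (\ref{om}) gives
\[
\omega\omega'^2\psi^{-2}\ge c\,\omega\kappa^2/\omega'^2\ge c\,r_0^{-2}t^{-1/3}.
\]
In both cases $b\psi A_v\succeq c\,r_0^{-2}t^{-1/3}I$ for large $K$. As $t\le\psi=\Theta^{-1}$, (\ref{supp}) follows.

\medskip{\it Step 2. Smoothing.} We use Richberg's patching argument \cite{R}. Let $\eta\in(0,\frac12)$ be so small that $|dz|\le3/r_0$ on $\{\tilde u-u\le2\eta\}$. For each $x$ in the compact set $F=\{\tilde u-u\ge\eta\}$, replace the function $v$ of Step 1 by
\[
v+\e_x\big(\rho_x^2-2d(x,\cdot)^2\big)\quad\text{on }\overline B(x,\rho_x).
\]
Choose $\rho_x,\e_x$ so small that the new function is at most $\tilde u+\eta$ and satisfies the two inequalities of (\ref{supp}) on the ball, with $2C$ and $c/2$. It is larger than $\tilde u$ near $x$ and strictly smaller than $\tilde u$ on the boundary of the ball.

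Select finitely many of these functions, $v_1,\dots,v_N$, so that at every point of $F$ one of them exceeds $\tilde u$. Add $v_0=u+\eta$, which exceeds $\tilde u$ outside $F$.

Let $\Psi$ be the convolution of $\max(t_0,\dots,t_N)$ with a product of even mollifiers of very small width. It is smooth and convex, $\Psi\ge\max$, and its partial derivatives $\Psi_p$ are nonnegative with sum $1$. It does not depend on a variable which is smaller than the maximum by more than twice the width. So $\hat u=\Psi(v_0,\dots,v_N)$, with each $v_p$ omitted outside its ball, is smooth on $M$. We may assume that $\tilde u\le\hat u\le\tilde u+2\eta$, and that $\Psi_0=0$ wherever $\hat u-u>2\eta$.

By the convexity of $\Psi$ and (\ref{Q}), $A_{\hat u}\succeq\sum\Psi_pA_{v_p}$. Hence $\hat u$ is admissible, and
\begin{equation}\label{hat}
|d\hat u|\le Cr_0^{-1}\Theta\ \text{ on } M,\qquad A_{\hat u}\succeq c\,r_0^{-2}\Theta^{4/3}I\ \text{ on }\{\hat u-u>2\eta\}.
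\end{equation}
The first of these inequalities gives (\ref{grad}).

\medskip{\it Step 3. Comparison of the functionals.} Let $\phi=\hat u-u\ge0$ and $u_t=u+t\phi$. By (\ref{EL}),
\[
E_k(u)-E_k(\hat u)\pm L\big(E_l(u)-E_l(\hat u)\big)=\int\phi\,e^{-(n-2k)u}\,\mathcal I_\pm,
\]
where
\[
\mathcal I_\pm=\int_0^1\big\{P_k(u_t)\pm Le^{-2(k-l)u_t}P_l(u_t)\big\}e^{-(n-2k)t\phi}\,dt .
\]
For fixed $u$ and $K$, the $u_t$ are bounded in $C^1$ independently of $\eta$. By (\ref{R}) and Lemma \ref{cont}, the set $\{\phi\le2\eta\}$ contributes $O(\eta)$. It remains to show that $\mathcal I_\pm\ge0$ where $\phi>2\eta$.

At such a point put $\bar H=A_{u_{1/2}}$ and $a=r_0^{-2}\Theta^{4/3}+|d\phi|^2$. By (\ref{mix}) and (\ref{hat}),
\[
\bar H\succeq caI,\qquad A_{u_t}\preceq2\bar H\ \ (0\le t\le1),\qquad A_{u_t}\succeq t\bar H\ \ (0\le t\le\tfrac12).
\]
Also $1+|du_t|^2\le C(r_0^{-2}\Theta^2+|d\phi|^2)$. Therefore
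\[
\frac{1+e^{-2u_t}}a+\frac{1+|du_t|^2}{a^2}\le CK^{-2}\Theta^{-2/3}.
\]
From (\ref{gain}) and (\ref{R}) we conclude that
\[
|R_k(u_t)|+e^{-2(k-l)u_t}|P_l(u_t)|\le CK^{-2}\Theta^{-2/3}\s_k(\bar H).
\]
On the other hand, $\phi\le1+b^{-1}\log\Theta$, so
\begin{align*}
\int_0^1\s_k(A_{u_t})e^{-(n-2k)t\phi}dt&\ge\s_k(\bar H)\int_0^{1/2}t^ke^{-(n-2k)t\phi}dt\\
&\ge\frac{c\,\s_k(\bar H)}{(1+\phi)^{k+1}}\ge c\,\Theta^{-2/3}\s_k(\bar H).
\end{align*}
Thus $\mathcal I_\pm\ge0$ if $K^2\ge C(1+L)$. Taking $\eta$ small gives (\ref{drop}).
\end{proof}

To treat parts (c) and (d) of Theorem \ref{main} together, define for $\Lambda\ge0$
\[
J_\Lambda(u)=E_k(u)+\Lambda\int e^{-(n-2k)u},\qquad Y(\Lambda)=\inf\frac{J_\Lambda(u)}{E_l(u)^\theta},
\]
where $u$ ranges over the admissible functions. The quotient does not change when a constant is added to $u$.

\begin{pro}\label{good}
Suppose that $Y(\Lambda)\le Y_{k,l}(\Sp^n)$. There are admissible functions $u$ with $E_l(u)=1$, with $J_\Lambda(u)$ arbitrarily close to $Y(\Lambda)$, and with
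\begin{equation}\label{grad2}
|du|\le Ce^{-m}e^{b(u-m)},\qquad m=\min u ,
\end{equation}
where $C$ depends only on $n,k,g_0$.
\end{pro}

\begin{proof}
Let $p(u)=e^{-(n-2k)\min u}$, and let $Y_\e$ be the infimum of $(J_\Lambda+\e p)/E_l^\theta$. Then $Y_\e\to Y(\Lambda)$ as $\e\to0$. Put $L=Y_{k,l}(\Sp^n)+2$ and take $\e$ so small that $Y_\e\le L-1$.

For $0<\delta<1$ choose $u$ with $E_l(u)=1$ and $J_\Lambda(u)+\e p(u)\le Y_\e+\delta$. By Proposition \ref{coer}, $\min u\le C$. Let $\hat u\ge u$ be given by Proposition \ref{reg}. Then
\begin{align*}
Y_\e\big(1-|E_l(\hat u)-1|\big)&\le Y_\e E_l(\hat u)^\theta\le J_\Lambda(\hat u)+\e p(\hat u)\\
&\le Y_\e+2\delta-L|E_l(\hat u)-1|-\e\big(p(u)-p(\hat u)\big).
\end{align*}
Hence $J_\Lambda(\hat u)\le Y_\e+2\delta$ and
\[
|E_l(\hat u)-1|+\e\big(p(u)-p(\hat u)\big)\le2\delta .
\]
Since $p(u)\ge c$, we get $\min u\le\min\hat u\le\min u+1$ when $\delta/\e$ is small. So (\ref{grad}) implies (\ref{grad2}) for $\hat u$. Finally, add a small constant to $\hat u$ to restore $E_l=1$.
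\end{proof}

\section{Proof of Theorem \ref{main}}

We first show that the sharp inequality on the sphere is stable under a change of the background metric. Write $\theta_j=\frac{n-2k}{n-2j}$.

\begin{lem}\label{trans}
Let $h_i$ be metrics on $\Sp^n$ converging smoothly to a round metric $h$. Suppose that $\gamma_i=e^{-2w_i}h_i$ is admissible and that $w_i$ is bounded in $C^1$. Then for $0\le j<k$,
\[
\liminf_{i\to\infty}\big\{E_k(\gamma_i)-Y_{k,j}(\Sp^n)E_j(\gamma_i)^{\theta_j}\big\}\ge0 .
\]
\end{lem}

\begin{proof}
We may assume that $w_i\to w$ uniformly and $dw_i\to dw$ weakly in $L^2$. Let $P$ be a smooth symmetric tensor field on $(\Sp^n,h)$ with values in the cone dual to $\oGk$. Transfer $P$ to the metric $h_i$ by the bundle isometry $(h^{-1}h_i)^{1/2}$, pair it with $S_{\gamma_i}$, and integrate by parts. By (\ref{Q}), the quadratic form $\langle P,Q(\cdot)\rangle$ is nonnegative. So weak lower semicontinuity gives, in the metric $h$,
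\[
\int\big\{w\dv\dv P+\langle P,S_h\rangle\big\}\ge\int\langle P,Q(dw)\rangle .
\]
The functions satisfying this for all $P$ form a convex, rotation invariant set. Averaging $w$ against a smooth approximate identity on $SO(n+1)$ therefore gives smooth functions whose Schouten tensors lie in $\oGk$. By (\ref{mix}), multiplication by a factor slightly less than $1$ makes them admissible.

We obtain admissible functions $w^\delta\to w$ uniformly, bounded in $C^1$. They satisfy the inequality on $(\Sp^n,h)$ by the definition of $Y_{k,j}(\Sp^n)$. For fixed $\delta$ and large $i$, $w^\delta$ is also admissible for $h_i$. Compare $w_i$ with $w^\delta$ by Lemma \ref{cont} in the background $h_i$. Then let $i\to\infty$ and $\delta\to0$.
\end{proof}

The next proof follows the usual concentration-compactness scheme, with the cut-off functions replaced by operations which preserve admissibility.

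\begin{pro}\label{cpt}
Suppose that $Y(\Lambda_i)\to Y_\infty<Y_{k,l}(\Sp^n)$. Let $u_i$ be admissible functions satisfying (\ref{grad2}), with $E_l(u_i)=1$ and $J_{\Lambda_i}(u_i)\to Y_\infty$. Then $u_i$ is bounded in $C^1$.
\end{pro}

\begin{proof}
Let $g_i=e^{-2u_i}g_0$ and $m_i=\min u_i=u_i(x_i)$. By Proposition \ref{coer}, $m_i\le C$ and $c\le\vol(g_i)\le C$.

Suppose first that $m_i$ is bounded below. Then $\varphi_i=e^{-(n-2)u_i/2}$ is bounded above, so $\int\varphi_i\ge c$. It is a supersolution of the conformal Laplacian, whose Green function has a positive lower bound. Hence $\varphi_i\ge c\int R_{g_0}\varphi_i\ge c$. Thus $u_i$ is bounded, and (\ref{grad2}) bounds $du_i$.

It remains to rule out that $r_i=e^{m_i}\to0$ along a subsequence. In the coordinates $y\mapsto\exp_{x_i}(r_iy)$ put $U_i=u_i-m_i$ and $h_i=r_i^{-2}g_0$. Then $g_i=e^{-2U_i}h_i$, and $h_i\to|dy|^2$ smoothly on compact subsets of $\R^n$.

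By (\ref{grad2}), a subsequence of $e^{-bU_i}$ converges locally uniformly to a Lipschitz function $\zeta$ on $\R^n$, with $0\le\zeta\le\zeta(0)=1$. The function $\zeta^{(n-2)/(2b)}$ is superharmonic, hence at least $c(1+|y|^2)^{1-n/2}$. So $U_i\to U$ locally uniformly, with locally bounded gradients, and
\begin{equation}\label{U}
0\le U\le\log(1+|y|^2)+C_0 .
\end{equation}
The volume bound gives $e^{-nU}\in L^1$. Since $\zeta$ is Lipschitz, $U\to\infty$ at infinity.

Let $H_i=A_{u_i/2}$ and $w_i=(r_i^2+d(x_i,\cdot)^2)^{-1}$, so that $w_ig_0=(1+|y|^2)^{-1}h_i$. By Proposition \ref{coer} we may assume that, locally weakly on $\R^n$,
\begin{gather*}
\s_j(g_i)\,dg_i\to\nu_j\qquad(0\le j\le k),\\
\Big\{\s_k(H_i+w_iI)e^{-(n-2k)u_i}+\sum_{j<k}\s_j(H_i)e^{-(n-2j)u_i}\Big\}dg_0\to\rho ,
\end{gather*}
where $\nu_j$ and $\rho$ are finite measures. Let $e_j=\nu_j(\R^n)$. Then $e_l\le1$ and $e_0=\int e^{-nU}dy>0$. Fix a smooth convex function $\chi$ with $\chi(s)=0$ for $s\le-1$ and $\chi(s)=s$ for $s\ge1$.

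\medskip\noindent{\bf Claim 1.} $e_k\le Y_\infty e_l^\theta$.

Given $\tau$, choose $R$ so that $U\ge\tau+2$ outside $B_{R-1}$. Define $u_i'=m_i+\tau+\chi(U_i-\tau)$ on $B_R$, and $u_i'=u_i$ on the rest of $M$. For large $i$ this function is smooth and admissible, and $u_i'\ge u_i$. It differs from $u_i$ only on $\Omega_i=B_R\cap\{U_i<\tau+1\}$.

Let $i\to\infty$ and then $\tau\to\infty$. The contribution of $\Omega_i$ to $E_j(u_i)$ tends to $e_j$. Its contribution to $E_j(u_i')$ tends to zero, for the following reasons.
\begin{itemize}
\item Where $|U_i-\tau|\le1$, (\ref{mix}) and (\ref{H}) give $A_{u_i'}\preceq CH_i$. In the limit $i\to\infty$ this part contributes at most $C\rho(\{U\ge\tau-2\})$.
\item Where $U_i<\tau-1$, the new metric is $e^{-2\tau}h_i$. In the limit this part contributes $0$ if $j\ge1$, and at most $\int\min\{e^{-n\tau},e^{-nU}\}dy$ if $j=0$.
\end{itemize}
Thus $E_l(u_i')=1-e_l+o(1)$ and $J_{\Lambda_i}(u_i')\le Y_\infty-e_k+o(1)$. By the definition of $Y(\Lambda_i)$,
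\[
e_k\le Y_\infty\big(1-(1-e_l)^\theta\big)\le Y_\infty e_l^\theta .
\]

\medskip\noindent{\bf Claim 2.} $e_k\ge Y_{k,j}(\Sp^n)e_j^{\theta_j}$ for $0\le j<k$.

We close up the metric with a spherical cap. Fix $R_0$, and choose $a$ so that $\Phi=\log(1+|y|^2)-a\le-1$ on $B_{R_0}$. Let $0<t<1$. By (\ref{U}), for all large $R$ we have $(1-t)U\le\Phi-2$ outside $B_{R-2}$. Set
\[
V_i=\Phi+\chi\big((1-t)U_i-\Phi\big)\ \text{ on } B_R,\qquad V_i=\Phi\ \text{ outside } B_R .
\]
For large $i$, $V_i=(1-t)U_i$ on $B_{R_0}$ and $V_i=\Phi$ outside $B_{R-2}$.

With a fixed cut-off function, form a metric $\tilde h_i$ equal to $h_i$ on $B_{R-1}$ and to $|dy|^2$ outside $B_R$. The metrics $e^{-2\Phi}\tilde h_i$ extend to $\Sp^n$ and converge smoothly to a round metric. By (\ref{mix}), $\gamma_i=e^{-2V_i}\tilde h_i$ is admissible for large $i$. So Lemma \ref{trans} applies to $\gamma_i$. We estimate its curvature in three regions.

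On $B_{R_0}$, (\ref{mix}) gives $(1-t)A_{u_i}\preceq S_{\gamma_i}\preceq A_{u_i}+4tH_i$. Taking eigenvalues with respect to $g_0$ and using $A_{u_i}\preceq2H_i$, we obtain
\[
\s_j(S_{\gamma_i})\ge(1-t)^j\s_j(A_{u_i}),\qquad \s_k(S_{\gamma_i})\le\s_k(A_{u_i})+Ct\,\s_k(H_i).
\]

On $B_{R-1}\setminus B_{R_0}$, (\ref{mix}) and (\ref{H}) give $S_{\gamma_i}\preceq C(H_i+w_ig_0)$ for large $i$, with $C$ independent of $R_0,a,t,R$. Also $U_i-V_i\le\min\{tU_i,U_i-\Phi\}$. By (\ref{U}), in the limit this region contributes to $E_k(\gamma_i)$ at most
\[
C\int_{|y|\ge R_0}\exp\big((n-2k)\min\{tU,\,a+C_0\}\big)\,d\rho .
\]

Outside $B_{R-1}$, the limiting contribution is that of the round metric $e^{-2\Phi}|dy|^2$. It tends to zero as $R\to\infty$.

Let $i\to\infty$, then $R\to\infty$, then $t\to0$. Lemma \ref{trans} and dominated convergence give
\[
Y_{k,j}(\Sp^n)\,\nu_j(B_{R_0})^{\theta_j}\le e_k+C\rho(\{|y|\ge R_0\}).
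\]
Claim 2 follows as $R_0\to\infty$.

\medskip
Claim 2 with $j=0$ shows that $e_k>0$, so $e_l>0$ by Claim 1. The two claims with $j=l$ then give $Y_{k,l}(\Sp^n)\le Y_\infty$, a contradiction.
\end{proof}

\begin{proof}[Proof of (a) of Theorem \ref{main}]
By (\ref{N}), $E_l(u)\le2^lN_l\le CE_k(u)^{1/\theta}$.
\end{proof}

\begin{proof}[Proof of (c) of Theorem \ref{main}]
On the sphere the round metric is extremal, by (\ref{sphere}). Otherwise $Y(0)<Y_{k,l}(\Sp^n)$ by part (b), proved in the next section. Propositions \ref{good} and \ref{cpt}, with $\Lambda_i=0$, give a minimizing sequence bounded in $C^1$. A subsequence converges uniformly. The limit defines a metric in $\overline{\mathcal C}_k$, which is extremal by Lemma \ref{cont}.
\end{proof}

\begin{proof}[Proof of (d) of Theorem \ref{main}]
Suppose that $Y(\Lambda)<Y_{k,l}(\Sp^n)-\e$ for all $\Lambda$, and let $\Lambda_i\uparrow\infty$. Propositions \ref{good} and \ref{cpt} give a uniformly bounded sequence $u_i$ for which $\Lambda_i\int e^{-(n-2k)u_i}$ is bounded. This is impossible.
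\end{proof}

\section{The best constant}

As in \cite{STW}, the test metric is obtained from a Yamabe metric by solving an auxiliary equation. The additional point is that a pointwise upper bound for its $\s_k$-curvature settles all $l$ at once.

\begin{proof}[Proof of (b) of Theorem \ref{main}]
Put $s_j(g)=\s_j(g)/c_j$, with $c_j$ as in (\ref{sphere}). By the solution of the Yamabe problem \cite{A,S}, there is a minimizer $g_1\in[g_0]$ for $Y_{1,0}$, which we normalize by $s_1(g_1)=1$. Its volume $V$ satisfies $Y_{1,0}(M,[g_0])=\frac n2V^{2/n}$. Moreover $V\le\vol(\Sp^n)$, with equality only for the conformal sphere.

We look for $g=e^{-2u}g_0\in\Ck$ with
\begin{equation}\label{aux}
s_k(g)\,dg=dg_1 .
\end{equation}
This equation reads $\s_k(A_u)=\psi e^{(n-2k)u}$ for a smooth $\psi>0$. It is solved by the continuity method, deforming $\psi$ linearly to $\s_k(g_0)$. Indeed, the linearization is invertible because $n>2k$. Comparing $A_u$ with $S_{g_0}$ at the extrema of $u$ bounds $|u|$. For admissible solutions of $\s_k(A_u)=f(x,u)$ with $f$ smooth and positive, a bound for $|u|$ implies a $C^2$ bound, on any compact manifold \cite{GW1,C}. The Evans--Krylov and Schauder theorems give the higher estimates.

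Write $g=e^{-2v}g_1$. Then (\ref{aux}) says that $s_k(g)=e^{nv}$. At a maximum point of $v$ we have $S_g\le S_{g_1}$, so Maclaurin's inequality gives
\[
e^{nv/k}=s_k(g)^{1/k}\le s_1(g)\le e^{2v}.
\]
Since $n/k>2$, it follows that $v\le0$ on $M$. Therefore $s_k(g)\le1$ and
\[
s_l(g)\ge s_k(g)^{l/k}\ge s_k(g).
\]
By (\ref{aux}), $E_k(g)=c_kV$ and $E_l(g)\ge c_lV$. Hence $Y_{k,l}(M,[g_0])\le c_kc_l^{-\theta}V^{1-\theta}$. In view of (\ref{sphere}), this is (\ref{best}).
\end{proof}

\section{Proof of Theorem \ref{ex}}

Let $3\le k<n/2$, and write $\mathcal D(g)=\dv_g\dv_gT_{k-1}(g^{-1}S_g)$.

\begin{lem}\label{star}
On some compact, connected, oriented $n$-manifold there is a smooth family of metrics $g_\delta$, $\delta\ge0$ small, with the following properties. For $\delta>0$, $g_\delta\in\Gk$. The metric $g_*$ at $\delta=0$ lies in $\Gamma_{k-1}^+$ and satisfies
\[
\s_k(g_*)=0,\qquad T_{k-1}(g_*^{-1}S_{g_*})>0,\qquad \mathcal D(g_*)\not\equiv0 .
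\]
\end{lem}

\begin{proof}
Let $(\Sigma,h)$ be a surface with Gauss curvature $K$. The Schouten tensor of $\Sigma\times\Sp^{n-2}$ has eigenvalues $\lambda(K)=(\alpha,\alpha,\beta,\dots,\beta)$, where
\[
\alpha=\frac{2K-(n-3)}{2(n-1)},\qquad \beta=\frac{n(n-3)-2K}{2(n-1)(n-2)} .
\]
At $K=n-3$ we have $\alpha=\beta>0$. As $K$ decreases, $\lambda(K)$ reaches $\partial\Gk$ at some $K_*$. There $\beta>0$ and $\beta>\alpha$.

At $K_*$, $T_{k-1}$ is positive definite. Otherwise $\s_{k-1}(\lambda|p)=\s_k(\lambda|p)=0$ for some $p$. Then the real-rooted polynomial $\prod_{q\ne p}(1+\lambda_qt)$ has two consecutive zero coefficients, so its degree is at most $k-2$. But its degree is at least $n-3$.

Put $F(K)=\s_k(\lambda(K))$ and $G(K)=\s_{k-1}(\lambda(K)|1)$. At $K_*$ we have $G>0$ and
\[
F'=\frac{\langle T_{k-1},\lambda(n-3)\rangle}{n-3-K_*}>0,\qquad G'=\frac{\beta-\alpha}{n-1}\binom{n-3}{k-3}\beta^{k-3}>0 .
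\]
The last inequality is where $k\ge3$ is used.

Next, $K_*\ne0$. Indeed, $\alpha/\beta=-(n-2)/n$ at $K=0$, so $F(0)$ is a positive multiple of
\begin{multline*}
n^2(n-k)(n-k-1)-2n(n-2)k(n-k)+(n-2)^2k(k-1)\\
=(n-1)\big\{(n-1)\big((n-2k+1)^2-n\big)+1\big\}.
\end{multline*}
The integer in braces is congruent to $1$ modulo $n-1$, so it is not zero.

Take a compact, connected, oriented surface $(\Sigma,h_*)$ of constant curvature $K_*$. Let $\Delta\varphi=-\nu\varphi$ with $\varphi\not\equiv0$ and $\nu$ large. Consider
\[
g(s,\tau,w)=e^{-2w}\big(e^{-2s\varphi-2\tau}h_*+g_{\Sp^{n-2}}\big),
\]
where $s,\tau\in\R$ and $w$ is a function on $\Sigma$ of mean zero. At the origin, the linearization of $\s_k$ is
\[
F'\dot K+G\Delta\dot w,\qquad \dot K=(2K_*-\nu)\varphi\,\dot s+2K_*\dot\tau .
\]
In the variables $(\dot\tau,\dot w)$ this is an isomorphism of H\"older spaces. The implicit function theorem gives $\tau(s),w(s)$ with $\s_k=0$, and $w(s)$ is smooth by ellipticity. Along this curve, at $s=0$, we have $\dot\tau=0$ and $\Delta\dot w=-F'\dot K/G$.

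For a product metric, $\mathcal D=\Delta(G(K))$. By Lemma \ref{div}, the linearization of $\mathcal D$ in $w$ at the origin is linear in $dw$ and $\n^2w$. It is invariant under local isometries of $\Sigma$, so it equals $a\Delta\dot w$ for a constant $a$ independent of $\nu$. Therefore
\[
\dot{\mathcal D}=G'\Delta\dot K+a\Delta\dot w=-\big(\nu G'+aF'/G\big)(2K_*-\nu)\varphi\not\equiv0
\]
for large $\nu$. Fix a small $s\ne0$ and set $g_\delta=g(s,\tau(s)+\delta K_*,w(s))$. The derivative of $\s_k(g_\delta)$ at $\delta=0$ is uniformly close to $2K_*^2F'>0$. All the assertions follow.
\end{proof}

We show that $g_\delta$ satisfies Theorem \ref{ex} for all small $\delta>0$.

\begin{proof}[Proof of (b) of Theorem \ref{ex}]
Let $\phi=-\mathcal D(g_*)$. We have $E_k(g_*)=0$, and by (\ref{EL}) the derivative of $E_k(e^{-2t\phi}g_*)$ at $t=0$ is $-\int\mathcal D(g_*)^2dg_*<0$. For a small fixed $t>0$, the metric $e^{-2t\phi}g_*$ thus lies in $\Gamma^+_{k-1}$ and has $E_k<0$. The same holds for $e^{-2t\phi}g_\delta$ when $\delta$ is small.
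\end{proof}

\begin{proof}[Proof of (a) of Theorem \ref{ex}]
Suppose that, for some $l$ and a sequence $\delta\to0$, an admissible $C^2$ metric $e^{-2u}g_\delta$ with $E_l=1$ attains $Y_\delta=Y_{k,l}(M,[g_\delta])$. We use $g_\delta$ as the background metric. Since $P_j$ is of second order, (\ref{EL}) holds for $C^2$ functions by approximation. Admissibility is an open condition, so
\begin{equation}\label{crit}
P_k(u)=\theta Y_\delta\,e^{-2(k-l)u}P_l(u).
\end{equation}
Testing with $g_\delta$ shows that $Y_\delta\to0$.

The volume of $e^{-2u}g_\delta$ is bounded. This is trivial if $l=0$. If $l\ge1$, it follows from the Sobolev type inequality for the pair $(l,0)$, whose constant is uniform because $g_*\in\Gamma_l^+$. Hence $\max u\ge-C$.

Let $O$ be a nonempty open set on which $|\mathcal D(g_*)|\ge c$, and let $T=T_{k-1}(g_\delta^{-1}S_{g_\delta})\ge cI$. Choose a smooth function $f$ whose critical points all lie in $O$, and put $\phi=-e^{Lf}$ with $L$ large. Then $\langle T,\n^2\phi\rangle\le-c$ outside $O$ for all small $\delta$.

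Let $\e=(\max\s_k(g_\delta))^{1/2}$, which tends to $0$, and let $x$ be a maximum point of $u-\e\phi$. At $x$ we have $u\ge-C$, $du=O(\e)$ and $\n^2u\le\e\n^2\phi$. By G\aa rding's inequality,
\[
0\le\langle T,A_u\rangle=\langle T,\n^2u\rangle+O(\e^2)\le\e\langle T,\n^2\phi\rangle+O(\e^2).
\]
This forces $x\in O$. It also shows that the nonnegative matrix $\e\n^2\phi-\n^2u$ has pairing $O(\e)$ with $T$, so $\n^2u(x)=O(\e)$.

By Lemma \ref{div}, the left side of (\ref{crit}) at $x$ is then $-\mathcal D(g_*)(x)+o(1)$, while the right side tends to $0$. This contradicts $x\in O$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{A} T. Aubin, \emph{Some nonlinear problems in Riemannian geometry}, Springer, 1998.
\bibitem{BG} T. Branson and A. R. Gover, Variational status of a class of fully nonlinear curvature prescription problems, Calc. Var. PDE 32 (2008).
\bibitem{CNS} L. Caffarelli, L. Nirenberg and J. Spruck, The Dirichlet problem for nonlinear second order elliptic equations III, Acta Math. 155 (1985).
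\bibitem{CGW} C. Chen, Z. Gao and W. Wu, Existence and optimal compactness for the $\s_k$-Yamabe problem, arXiv:2612.29144.
\bibitem{C} S.-Y. S. Chen, Local estimates for some fully nonlinear elliptic equations, Int. Math. Res. Not. (2005).
\bibitem{Ga} L. G\aa rding, An inequality for hyperbolic polynomials, J. Math. Mech. 8 (1959).
\bibitem{GLW} Y. Ge, C.-S. Lin and G. Wang, On the $\s_2$-scalar curvature, J. Differential Geom. 84 (2010).
\bibitem{GeW1} Y. Ge and G. Wang, On a fully nonlinear Yamabe problem, Ann. Sci. \'Ecole Norm. Sup. 39 (2006).
\bibitem{GeW2} Y. Ge and G. Wang, On a conformal quotient equation, Int. Math. Res. Not. (2007).
\bibitem{GWW} Y. Ge, G. Wang and W. Wei, Optimal geometric inequalities and fully nonlinear conformal flows, arXiv:2609.11421.
\bibitem{GW1} P. Guan and G. Wang, Local estimates for a class of fully nonlinear equations arising from conformal geometry, Int. Math. Res. Not. (2003).
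\bibitem{GW} P. Guan and G. Wang, Geometric inequalities on locally conformally flat manifolds, Duke Math. J. 124 (2004); arXiv:math/0302343.
\bibitem{IL} H. Ishii and P.-L. Lions, Viscosity solutions of fully nonlinear second-order elliptic partial differential equations, J. Differential Equations 83 (1990).
\bibitem{LN} Y. Y. Li and L. Nguyen, Existence and uniqueness of Green's functions to nonlinear Yamabe problems, arXiv:2001.00993.
\bibitem{MW} X.-N. Ma and W. Wu, $\s_k$-Yamabe measure, arXiv:2407.17736.
\bibitem{P} J. W. Peteranderl, The sharp $\s_k$-curvature inequality on locally conformally flat manifolds in quantitative form, arXiv:2609.13133.
\bibitem{R} R. Richberg, Stetige streng pseudokonvexe Funktionen, Math. Ann. 175 (1968).
\bibitem{S} R. Schoen, Conformal deformation of a Riemannian metric to constant scalar curvature, J. Differential Geom. 20 (1984).
\bibitem{STW} W. Sheng, N. S. Trudinger and X.-J. Wang, The Yamabe problem for higher order curvatures, J. Differential Geom. 77 (2007).
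\bibitem{TW} N. S. Trudinger and X.-J. Wang, Hessian measures II, Ann. of Math. 150 (1999).
\bibitem{V} J. Viaclovsky, Conformal geometry, contact geometry, and the calculus of variations, Duke Math. J. 101 (2000).
\end{thebibliography}
\end{document}
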